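# A 3.48-Approximation for the Minimum Latency Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

The minimum latency problem asks for a tour of a finite metric space, starting at a given origin, that minimizes the sum of the arrival times at the points. Blum, Chalasani, Coppersmith, Pulleyblank, Raghavan and Sudan gave the first constant-factor approximation in 1994. Since 2003 the best factor known has been the $3.591\ldots$ of Chaudhuri, Godfrey, Rao and Talwar. We give a deterministic polynomial-time algorithm with factor $3.476$, which also allows arbitrary weights on the points. The earlier algorithms repeatedly imitate a prefix of the optimal tour. Ours skips the beginning of that prefix in more than half of its rounds, and pays for the points it misses with the extra coverage that independent sampling provides.

## 1. Introduction

A repairman leaves a depot to call on a number of customers, and wants to keep their average wait small. We study the weighted form of this question.

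> We are given an origin $o$, a set $V$ of $n$ further points, symmetric distances $d$ obeying the triangle inequality, and a weight $w_v\ge0$ for each $v\in V$. The *latency* of $v$ in a tour from $o$ is the distance covered before $v$ is first reached. Find a tour that minimizes the weighted sum of the latencies.

We call such a tour a minimum latency tour (MLT) and write $\mathrm{OPT}$ for its cost.

Blum et al. [4] observed that the problem is MAX SNP-hard, and gave approximation factors of 144 and 72. Their method is to concatenate round trips of geometrically increasing length, each covering many points. Goemans and Kleinberg [9] refined the concatenation. If the lengths grow by a factor $r$, and both the initial length and the direction of each trip are random, then walking around a sequence of trees loses a factor of
$$\frac{1+r}{\ln r}.$$
The minimum of this expression is $3.591\ldots$. A further factor was lost in finding the trees, and this was brought down to 2 in [2, 3, 8]. Chaudhuri, Godfrey, Rao and Talwar [6] removed it by comparing their trees with paths. Post and Swamy [12] later obtained essentially the same ratio from linear programming relaxations. The recent paper [10] still lists it as the best known for general metrics.

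More is known in special spaces. Archer and Blasiak [1] obtained 3.03 for weighted trees, and Sitters [13] gave approximation schemes for trees, planar graphs and the Euclidean plane. Skachkov and Dorn [14] give an efficient scheme for Euclidean spaces of fixed dimension.

### 1.1. Our Results

For every fixed $\epsilon>0$ we approximate the MLT in any metric space within a factor $\rho+\epsilon$ (Theorem 8), where
$$\rho=(1-\delta)\,\frac{1+r}{\ln r}=3.4757\ldots,\qquad r=\frac{16}{5},\quad \delta=\frac{115}{3072}.$$

Fix deadlines $t_1,t_2,\ldots$ that grow by the factor $r$. In the earlier algorithms, the $i$th tree competes with all that the optimal tour does up to time $t_i$. We let it compete with a *window* of that tour, from an earlier deadline $t_a$ to $t_i$. The tree is then shorter by $t_a$.

The difficulty is that we do not know which points the optimal tour visits in which window. A linear program tells us only a fraction $y_i$ to which a given point has been visited by time $t_i$. A random tree for the window covers the point with probability about $y_i-y_a$, so it may miss a point that is already due. However, if $a\le i-2$, the skipped fraction $y_a$ has been sampled at least twice in earlier rounds, while the linear program counts it only once. Lemma 6 shows that this surplus pays for all the misses, provided the windows follow a suitable random pattern. This lemma is the main new ingredient.

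Several other ingredients are borrowed. The trees come from [6], and the random initial length and random direction come from [9]. Configuration linear programs for latency, their solution by approximate separation, and independent sampling from them appear in Chakrabarty and Swamy [5] and in [12]. Cutting time into independent pieces, each with a constant number of deadlines, is an idea of Sitters [13].

Section 2 collects the facts we need about trees, and Section 3 gives the algorithm.

## 2. Trees and Walks

### 2.1. Walking around a tree

Our trees need not contain the origin. The following form of the random direction argument lets us start and finish anywhere in a tree at no extra cost.

**Lemma 1:** *Let $T$ be a tree of length $L$, and let $s,s'$ be vertices of $T$. There are two walks from $s$ to $s'$, each visiting all of $T$, whose average length is $2L$, and in which the average time of first arrival at any given vertex is at most $L$.*

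**Proof:** Let $K$ be the path from $s$ to $s'$ in $T$, and let $h$ be its length. The first walk follows $K$ and explores each subtree hanging from $K$ depth-first on the way. Its length is $2L-h$. The second walk goes along $K$ to $s'$, follows the first walk backwards to $s$, and goes along $K$ to $s'$ again. Its length is $2L+h$. A vertex reached at time $x$ by the first walk is reached by time $h+(2L-h-x)=2L-x$ by the second. □

### 2.2. Trees that compete with paths

We use the following result of Chaudhuri et al., in the form used by Chekuri, Korula and Pál [7] for orienteering.

**Lemma 2 ([6]; see also [7]):** *Fix $\eta>0$. Given an undirected graph with nonnegative edge lengths, vertices $s,s'$ and an integer $k$, one can find in polynomial time a tree that contains $s$ and $s'$, spans at least $k$ vertices, and is at most $1+\eta$ times as long as the shortest walk from $s$ to $s'$ visiting at least $k$ distinct vertices.*

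We do not need the version with $\eta=0$, which is known only for certain values of $k$ (see [10]). We do need penalties on the points, and these are introduced by the usual scaling.

**Corollary 3:** *Fix $\eta>0$. Let $Y$ be a finite metric space with penalties $\pi\ge0$, and let $s,s'\in Q\subseteq Y$. Let $\mathcal P$ be the family of walks from $s$ to $s'$ that visit all of $Q$ and have length at most $L$. If $\mathcal P\neq\emptyset$, we can find in polynomial time a tree $T$ that contains $Q$, has length at most $(1+\eta)L$, and satisfies*
$$\pi(Y\setminus T)\le(1+\eta)\min_{P\in\mathcal P}\pi(Y\setminus P).$$

**Proof:** Let $P$ attain the minimum. Guess the largest penalty $h$ of a point missed by $P$, with $h=0$ if there is none. Then $P$ visits all of $Q'=Q\cup\{v:\pi_v>h\}$.

For $v\notin Q'$ put $m_v=\lceil \pi_v|Y|/(\eta h)\rceil$, or $m_v=0$ if $h=0$. For $v\in Q'$ put $m_v=2+m(Y\setminus Q')$. Replace each $v$ by $m_v$ copies at mutual distance zero. The new instance has polynomial size. Guess $k=m(P)$ and apply Lemma 2 to distinct copies of $s$ and $s'$. Identifying copies and deleting redundant edges gives a tree $T$ of length at most $(1+\eta)L$ with
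$$m(Y\setminus T)\le m(Y\setminus P)\le m(Y\setminus Q').$$
Hence $T$ contains $Q'$, and
$$\pi(Y\setminus T)\le\pi(Y\setminus P)+\eta h\le(1+\eta)\,\pi(Y\setminus P).$$
There are polynomially many guesses. Among the resulting trees that contain $Q$ and obey the length bound, we return one of least penalty. □

## 3. The Approximation Algorithm

After scaling, merging coincident points, and leaving points of weight zero to the end, we may assume that all distances and weights are positive integers. Let $W=w(V)$, so that $W\le\mathrm{OPT}$.

Fix an optimal tour. Let $\tau_v$ be the latency of $v$ in it, and let $u(t)$ be the total weight of the points with $\tau_v>t$. Then $u$ is nonincreasing and
$$\mathrm{OPT}=\int_0^\infty u(t)\,dt .$$
Also $u(t)=0$ for $t\ge\Delta$, where $\Delta$ is $n$ times the largest distance.

We allow a walk to stop between points. Join every two points of $V\cup\{o\}$ by a segment whose length is their distance, and let $X$ be the resulting space with its shortest-path metric. The optimal tour moves through $X$ at unit speed and then rests at its last point. Any walk in $X$ that starts at $o$ and visits $V$ can be shortcut to a tour without increasing any latency.

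Throughout, $r=16/5$ and $\delta=115/3072$. An integer $M\ge6$ and a rational $\eta\in(0,1)$ are constants to be chosen at the end. For $1\le i\le M$ put
$$c_i=\begin{cases}1-\delta&\text{if }4\le i\le M-2,\\ 1&\text{otherwise.}\end{cases}$$

### 3.1. Reduction to epochs

The *epoch of scale* $t_1>0$ has deadlines $t_0=0$ and $t_i=t_1r^{i-1}$ for $1\le i\le M$.

**Definition:** A *plan* for an epoch consists of

- checkpoints $q_0=o,q_1,\ldots,q_M$ in $X$;
- integers $a_1,\ldots,a_M$ with $0\le a_i<i$ and $a_M=0$;
- trees $T_1,\ldots,T_M$, where $T_i$ contains $q_{a_i},\ldots,q_i$ and has length at most $(1+\eta)^2\ell_i$, with $\ell_i=t_i-t_{a_i}$.

Put $\ell_{M+1}=rt_M$, and let $U_i$ be the weight of the points that are vertices of none of $T_1,\ldots,T_i$. The *cost* of the plan is
$$\Phi=\sum_{i=1}^M(\ell_i+\ell_{i+1})\,U_i .$$

**Lemma 4:** *Suppose we have plans of costs $\Phi_0,\ldots,\Phi_K$ for the epochs of scales $\sigma,\sigma r^M,\ldots,\sigma r^{KM}$, with $\Phi_K=0$. Then we can construct a tour of total weighted latency at most $(1+\eta)^2\bigl(\sigma W+\sum_k\Phi_k\bigr)$.*

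**Proof:** Take the epochs in order. Within an epoch, round $i$ walks around $T_i$ from $q_{i-1}$ to $q_i$, except that round $M$ finishes at $q_0=o$. This is possible because $a_i<i$ and $a_M=0$. Since $\Phi_K=0$, every point belongs to some tree. We regard a point as served only in the first round whose tree contains it.

Consider a round whose tree has length $L$. Let $U$ and $U'$ be the unserved weight before and after it; these depend only on the trees. Averaged over the two walks of Lemma 1, the weighted waiting time accumulated during the round is at most
$$(U-U')L+2U'L=L(U+U').$$
We use the better walk.

Now sum over all rounds and collect the two terms involving each unserved weight. The first round of an epoch has $\ell_1=t_1$, which equals the $\ell_{M+1}$ of the preceding epoch. The weight unserved after round $i$ of an epoch is at most the $U_i$ of that epoch. Finally, the initial weight $W$ is multiplied by at most $(1+\eta)^2\sigma$. This gives the bound. □

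### 3.2. A linear program for the windows

Fix an epoch. A *window* is a pair $(a,b)$ with $0\le a<b\le M$. Note that $t_b-t_a\ge t_1$ for every window.

**Definition:** A *fractional plan* consists of

- checkpoints $q_0=o,q_1,\ldots,q_M$;
- numbers $1=z_{v,0}\ge z_{v,1}\ge\cdots\ge z_{v,M}\ge0$ for each $v\in V$;
- for each window $(a,b)$, an explicitly listed distribution on trees $T$ that contain $q_a,\ldots,q_b$ and have length at most $(1+\eta)^2(t_b-t_a)$, such that
$$\Pr[v\notin T]\le(1+\eta)(1-z_{v,a}+z_{v,b})\qquad\text{for all }v\in V.\tag{1}$$

Its *value* is $\sum_v w_v\sum_{i=1}^M c_it_iz_{v,i}$.

**Lemma 5:** *A fractional plan of value at most $\sum_{i=1}^M c_it_i\,u(t_i)$ can be found in polynomial time.*

**Proof:** We guess the checkpoints, write a linear program over walks, and solve it using trees.

*The checkpoints.* Let $N$ consist of the points of $X$ that lie on a segment at distance $k\eta t_1$ from one of its ends, for an integer $0\le k\le r^M/\eta$. Then $|N|=O(n^2)$, so we can try all $q_1,\ldots,q_M\in N$. We discard a choice unless, for each window $(a,b)$, the walk $q_a,\ldots,q_b$ has length at most $(1+\eta)(t_b-t_a)$.

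One choice follows the optimal tour. At time $t_i$, that tour is at most $t_i$ along a segment from the last point it visited. Moving back along this segment if necessary, we find a time $\theta_i\in[t_i-\eta t_1,\,t_i]$ at which the tour is at a point $q_i\in N$, with no $\tau_v$ in $(\theta_i,t_i]$. Put $\theta_0=0$.

The times $\theta_i$ increase. Between $\theta_a$ and $\theta_b$ the tour passes through $q_a,\ldots,q_b$ and through every $v$ with $t_a<\tau_v\le t_b$. This part of the tour has length at most
$$t_b-t_a+\eta t_1\le(1+\eta)(t_b-t_a).$$
In particular this choice, which we call *correct*, is not discarded.

*The program.* Fix a surviving choice and let $Y=V\cup\{q_0,\ldots,q_M\}$. Let $\mathcal P_{ab}$ be the family of vertex sets of walks in $Y$ from $q_a$ to $q_b$ that visit $q_a,\ldots,q_b$ and have length at most $(1+\eta)(t_b-t_a)$. This family is nonempty.

Minimize $\sum_v w_v\sum_i c_it_iz_{v,i}$ over nonnegative variables $z_{v,i}$ and $p_{ab,P}$, subject to $1=z_{v,0}\ge\cdots\ge z_{v,M}$ and, for every window,
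$$\sum_{P\in\mathcal P_{ab}}p_{ab,P}=1,\qquad \sum_{P\in\mathcal P_{ab}:\,v\notin P}p_{ab,P}\le1-z_{v,a}+z_{v,b}\quad(v\in V).\tag{2}$$
Setting every $z_{v,i}=1$ shows that the program is feasible. Call its optimum $Z$.

For the correct choice, we may use the parts of the optimal tour described above, with $z_{v,i}=1$ if $\tau_v>t_i$ and $z_{v,i}=0$ otherwise. For that choice, therefore, $Z\le\sum_i c_it_iu(t_i)$. It now suffices to find, for each surviving choice, a fractional plan of value at most $Z$, and to keep the best.

*Solving it.* The dual has polynomially many variables. Among them are $\mu_{ab}$ and $\pi_{ab}(v)\ge0$, corresponding to (2). Besides polynomially many explicit constraints, it has the constraints
$$\mu_{ab}\le\pi_{ab}(V\setminus P)\qquad(P\in\mathcal P_{ab}).\tag{3}$$
Given a target $B$, add the explicit constraint that the dual objective is at least $B$, and run the ellipsoid method [11]. At a query point satisfying the explicit constraints, apply Corollary 3 to each window, with penalties $\pi_{ab}$ on $V$ and zero elsewhere. For the resulting tree $T$, test the inequality
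$$\mu_{ab}\le\pi_{ab}(V\setminus T)/(1+\eta).\tag{4}$$
If it fails, use it as the separating inequality. If it holds for every window, then all of (3) holds, and we stop with the conclusion $B\le Z$.

If we never stop in this way, the run ends with polynomially many inequalities (4) that are jointly infeasible with the explicit constraints. Consider the dual with these inequalities in place of (3), and without the target. It is feasible, since zero satisfies it, and its optimum is below $B$. Its primal is our program with the generated trees in place of the walks, and with the left side of each inequality in (2) divided by $1+\eta$. Solving this primal gives a fractional plan of value below $B$.

By bisection on $B$ we obtain a fractional plan of value below $Z+2^{-p}$, for any polynomially bounded $p$. Both $Z$ and the optimum of the restricted primal are values of basic solutions. Their encoding lengths are bounded by a polynomial that does not depend on which trees were generated. So for a large enough polynomial $p$, the value found is at most $Z$. □

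### 3.3. Choosing the windows

We choose a sequence of *lags* $\lambda_1,\lambda_2,\ldots$ at random from five periodic patterns:

- each of the two shifts of $\infty,2,\infty,2,\ldots$ has probability $3/10$;
- each of the three shifts of $\infty,3,3,\infty,3,3,\ldots$ has probability $2/15$.

Set $a_i=\max\{0,i-\lambda_i\}$ for $i<M$, and $a_M=0$. An infinite lag thus means that the round uses a whole prefix. For every $i$,
$$\Pr[\lambda_i=2]=\tfrac3{10},\qquad \Pr[\lambda_i=3]=\tfrac4{15},\qquad \Pr[\lambda_i=\lambda_{i+1}=3]=\tfrac2{15}.\tag{5}$$
Two consecutive finite lags must both equal 3, and three consecutive lags are never all finite.

For $4\le i\le M-1$, the expected length of the $i$th window is
$$\mathrm E[\ell_i]=t_i\Bigl(1-\frac{3}{10r^2}-\frac{4}{15r^3}\Bigr)=(1-\delta)t_i .$$
Write $\omega_i=\ell_i+\ell_{i+1}$. For $1\le i\le M$ it follows that
$$\omega_i\le(1+r)t_i\quad\text{always},\qquad \mathrm E[\omega_i]\le(1+r)c_it_i.\tag{6}$$

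The next lemma says that we keep this entire saving in length, in spite of the points that the windows miss.

**Lemma 6:** *Let $1=z_0\ge z_1\ge\cdots\ge z_M\ge0$, and put $S_i=\prod_{j=1}^{i}(1-z_{a_j}+z_j)$. Then*
$$\mathrm E\Bigl[\sum_{i=1}^M\omega_iS_i\Bigr]\le(1+r)\sum_{i=1}^M c_it_iz_i .$$

**Proof:** Put $y_i=1-z_i$, with $y_i=0$ for $i\le0$. Let $g_i=y_{a_i}$ be the fraction skipped in round $i$. We have $S_0=1$, $S_i=z_iS_{i-1}+g_iS_{i-1}$ and $g_1=0$. By induction,
$$S_i=\sum_{j=1}^i z_jS_{j-1}\,g_{j+1}\cdots g_i .$$
Any product of three consecutive $g$'s vanishes. Therefore
$$\sum_{i=1}^M\omega_iS_i=\sum_{j=1}^M z_jS_{j-1}R_j,\qquad R_j=\omega_j+\omega_{j+1}g_{j+1}+\omega_{j+2}g_{j+1}g_{j+2},\tag{7}$$
where terms with an index above $M$ are omitted. It is enough to prove $\mathrm E[S_{j-1}R_j]\le(1+r)c_jt_j$ for each $j$. Fix $j$, and write $x=y_{j-1}$ and $x'=y_{j-2}$.

We first bound $S_{j-1}$. In every pattern $a_i\le\max\{0,i-2\}$, so
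$$1-z_{a_i}+z_i=1-(y_i-y_{a_i})\le\exp\bigl(-(y_i-y_{i-2})\bigr).$$
On multiplying over $i\le j-1$, the exponents telescope. Thus, in every pattern,
$$S_{j-1}\le\exp(-x-x').\tag{8}$$

Next we bound $\mathrm E[R_j]$. The number $g_{j+1}$ is at most $x$ if $\lambda_{j+1}=2$, at most $x'$ if $\lambda_{j+1}=3$, and zero otherwise. The product $g_{j+1}g_{j+2}$ is at most $xx'$ if both lags equal 3, and zero otherwise. By (5) and (6),
$$\mathrm E[R_j]\le(1+r)t_j\Bigl(c_j+\frac{3r}{10}\,x+\frac{4r}{15}\,x'+\frac{2r^2}{15}\,xx'\Bigr).$$
Here $3r/10=0.96$, $4r/15<0.86$ and $2r^2/15<1.37$, while $c_j\ge1-\delta>0.96$. So the expression in parentheses is at most
$$c_j(1+x+x'+2xx')\le c_j\Bigl(1+(x+x')+\frac{(x+x')^2}{2}\Bigr)\le c_j\exp(x+x').$$
Since (8) holds for every pattern and $R_j\ge0$, we conclude that
$$\mathrm E[S_{j-1}R_j]\le\exp(-x-x')\,\mathrm E[R_j]\le(1+r)c_jt_j. \qquad\square$$

**Corollary 7:** *For any epoch, we can find in deterministic polynomial time a plan of cost*
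$$\Phi\le(1+\eta)^M(1+r)\sum_{i=1}^M c_it_i\,u(t_i).$$

**Proof:** Take the fractional plan of Lemma 5 and choose a random pattern. Given the pattern, draw $T_1,\ldots,T_M$ independently, with $T_i$ taken from the distribution for the window $(a_i,i)$. Every outcome is a plan.

Conditional on the pattern, (1) shows that $v$ is missed by all of $T_1,\ldots,T_i$ with probability at most
$$(1+\eta)^M\prod_{j\le i}(1-z_{v,a_j}+z_{v,j}).$$
The coefficients $\omega_i$ in $\Phi$ depend on the pattern alone. We may therefore apply Lemma 6 to each point and sum with the weights $w_v$, which gives the stated bound for $\mathrm E[\Phi]$.

There are five patterns and, as $M$ is constant, polynomially many choices of trees. We examine them all and keep the cheapest plan. □

### 3.4. The approximation factor for metric spaces

**Theorem 8:** *For every fixed $\epsilon>0$ there is a deterministic polynomial-time $(\rho+\epsilon)$-approximation algorithm for the weighted MLT in any metric space, where*
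$$\rho=\frac{20699}{5120\,\ln(16/5)}=3.4757\ldots$$
*In particular, there is a polynomial-time $3.476$-approximation algorithm.*

**Proof:** Let $0<\sigma\le\eta$. Apply Corollary 7 to the scales $\sigma r^{kM}$ for $k=0,1,\ldots$, ending with the first scale that is at least $\Delta$. The last plan has cost zero, because $u$ vanishes at its deadlines $t_1,\ldots,t_M$. Put $f(t)=t\,u(t)$. Since $\sigma W\le\eta\,\mathrm{OPT}$, Lemma 4 gives a tour of cost at most
$$(1+\eta)^2\Bigl(\eta\,\mathrm{OPT}+(1+\eta)^M(1+r)F(\sigma)\Bigr),\qquad F(\sigma)=\sum_{i=1}^M c_i\sum_{k\ge0}f(\sigma r^{kM+i-1}).\tag{9}$$

Suppose first that $\sigma=\eta r^{-\xi}$, with $\xi$ uniform on $[0,M]$. For fixed $i$, the logarithms of the numbers $\sigma r^{kM+i-1}$, $k\ge0$, are uniform on consecutive intervals of length $M\ln r$. Hence
$$\mathrm E\sum_{k\ge0}f(\sigma r^{kM+i-1})\le\frac1{M\ln r}\int_0^\infty f(t)\,\frac{dt}{t}=\frac{\mathrm{OPT}}{M\ln r}.$$
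As $\sum_ic_i=M(1-\delta)+5\delta$, some $\sigma\in[\eta r^{-M},\eta]$ satisfies
$$F(\sigma)\le\frac{1-\delta+5\delta/M}{\ln r}\,\mathrm{OPT}.$$

Round this $\sigma$ up to the nearest number of the form $\eta(1+\eta)^{-m}$, with $m\ge0$ an integer. Because $u$ is nonincreasing, $F$ grows by a factor of at most $1+\eta$. The interval $[\eta r^{-M},\eta]$ contains a constant number of such values, and the algorithm tries them all. Each requires $O(1+\log\Delta)$ epochs, so the running time is polynomial.

By (9), the best tour found has approximation ratio at most
$$(1+\eta)^2\Bigl(\eta+(1+\eta)^{M+1}\,\frac{(1+r)(1-\delta+5\delta/M)}{\ln r}\Bigr).$$
Choosing first $M$ large and then $\eta$ small makes this at most $\rho+\epsilon$. □

## 4. Conclusion

The constant $3.591\ldots$ is not the approximation threshold for the metric MLT. The natural target is $2+\epsilon$, the factor obtained for a single path through $k$ points by doubling the tree of Lemma 2. We have not reached it, and the gap is large. Our patterns are not fully optimized, but the proof of Lemma 6 leaves little room for more windows of lag 2: it needs $r\Pr[\lambda_i=2]\le1-\delta$, and the two sides are already $0.96$ and $0.9625\ldots$.

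Two questions seem relevant to a larger improvement. Can the trees for different windows be sampled with negative correlation, so that fewer rounds need a whole prefix? Can the doubling of the trees be replaced by a cheaper parity correction, as in Christofides' algorithm? It would also be useful to have a fast algorithm with factor below $3.59$, since the exponent of our running time depends on $\epsilon$.
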